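# Mass Generation in the Nonlinear σ-Model: the Asymptotic Freedom Exponent for all N ≥ 4

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exponential scale of the mass of the two-dimensional $O(N)$ nonlinear σ-model on the square lattice, for every $N\ge4$. As the inverse temperature $\beta$ tends to infinity, the mass is $\exp\{-(1+o(1))\,2\pi\beta/(N-2)\}$, as asymptotic freedom predicts. We also find the limit of the two-point function on all logarithmic scales. To our knowledge the exponent was not known for any $N\ge5$. The proof uses neither a $1/N$ expansion nor a cluster expansion.

## 1 Introduction

We consider the two-dimensional Euclidean nonlinear σ-model, a real $N$-component field with formal Lagrangian
$$\mathcal L=\frac{\beta}{2}(\partial\phi)^2,\qquad \phi^2=1,\qquad \beta=\frac N\lambda. \tag{1}$$
The cutoff is a square lattice of unit spacing. The number $N$ is fixed and $\lambda$ is small, so that many scales separate the cutoff from the correlation length. According to perturbation theory [2], integrating out all lengths up to $L$ replaces $\beta$ by $\beta-\frac{N-2}{2\pi}\log L$. One therefore expects a mass
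$$m\sim c_N\,\beta^{1/(N-2)}e^{-2\pi\beta/(N-2)}. \tag{2}$$
The power of $\beta$ comes from the two-loop term, and $c_N$ is predicted by the Bethe Ansatz [3].

The first rigorous results required large $N$. Kupiainen [4] obtained a gap on the lattice for $N$ exponentially large in $1/\lambda$. Kopper [1] treated a continuum cutoff, with the constraint softened to a quartic potential. Under the condition $N^{-1/6}<\mathrm{const}\cdot e^{-4\pi/\lambda}$ he proved decay with a mass close to the solution of the gap equation, which is of order $e^{-2\pi/\lambda}$. See [5] for a recent large $N$ result on the linear σ-model.

Exponential decay on the lattice has since been proven for all $N\ge3$ and all $\beta$ [6,7,8]. For $N=4$ the asymptotics (2) is established in [9], and for $N=3$ a massive continuum limit is constructed in [10]. For $N\ge5$ the best upper bound on the correlation length that we know of is the $O(4)$ scale $\exp\{\pi\beta+O(\sqrt{\beta\log\beta})\}$, see [9,11]. The infrared bound [12] gives the lower bound $\exp\{(1-o(1))2\pi\beta/N\}$.

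We replace both exponents by the one in (2). For every $N\ge4$ we prove
$$m=\exp\Big\{-(1+o(1))\,\frac{2\pi\beta}{N-2}\Big\} \tag{3}$$
and, uniformly in $x$,
$$\langle\phi_0\cdot\phi_x\rangle=\Big(1-\frac{N-2}{2\pi\beta}\log(1+|x|)\Big)_+^{\frac{N-1}{N-2}}+o(1). \tag{4}$$
Thus the exponent $2\pi/\lambda$ of the gap equation has to be multiplied by $N/(N-2)$.

The lower bound on $m$ comes from following the stiffness of a block, that is, its response to a twist. We compare it with the stiffness of a mixture of spheres and show that this comparison survives a renormalization step with the rate $N-2$. The upper bound on $m$ comes from reflection positivity. Positivity in the axis and diagonal directions implies a lattice spectrum condition, which makes conditional variances of block spins convex in the logarithm of the scale. Together with the stiffness bound, this determines the flow of the block spins.

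Ch. 2 defines the model and proves the spectrum condition. Ch. 3 separates regular from irregular blocks and collects the bounds on the former. Ch. 4 carries out the renormalization step and proves the Theorem.

We end with some comments on the closest work. The preliminary estimate in [9] already conditions on the boundaries of small squares and extracts a loss of stiffness from commutators, by integration by parts. Our step has the same structure. That estimate rests on the identification of $S^3$ with the unit quaternions, and the new ingredients which replace this are Lemma 6 and the completion (28). Positivity for all mirrors, as in Lemma 2, is proven in three dimensions in [14], also through the fact that two layers determine a Gibbs state. Mirror positivity is used there and in [15] to study rotation invariance. The Peierls argument for Wolff clusters follows [8,17], and Lemma 11c is a form of Mermin's inequality [18].

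We do not obtain all of (2). The prefactor is not determined, so for $N=4$ the result of [9] on $m$ is sharper than ours. Lemma 6 fails for $N=3$, and we make no claim in that case. Finally, we treat the lattice cutoff only and our constants depend on $N$, so the limit $N\to\infty$ at fixed $\lambda$ studied in [1] is not included.

## 2 Presentation and Definition of the Lattice Model

On the torus $(\mathbb Z/n\mathbb Z)^2$, $n$ even, the spins $\phi_x\in S^{N-1}$ are distributed according to
$$Z^{-1}\exp\Big(\beta\sum_{xy}\phi_x\cdot\phi_y\Big)\prod_xd\phi_x, \tag{5}$$
where the sum runs over bonds. We write $\langle\cdot\rangle$ for any weak limit point as $n\to\infty$. It is a Gibbs state, invariant under $O(N)$ and under all lattice symmetries. We set $G(x)=\langle\phi_0\cdot\phi_x\rangle$.

From now on $N\ge4$ and $\beta$ is large. The constants in $O(\cdot)$ depend only on $N$ unless stated otherwise. Translations are denoted by $\tau_x$, and $^*$ denotes transposition. An invariant state is *reflection positive* (RP) for a reflection $\theta$ if $\langle F\,\theta F\rangle\ge0$ for all real local continuous $F$ supported in one closed half plane.

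**Lemma 1.**

a) The state is RP for horizontal and vertical lines through sites or through midpoints of bonds.

b) If $f$ has finite support, $\sum f_x=0$ and $|v|=1$, then
$$\big\langle e^{\sum f_x\,v\cdot\phi_x}\big\rangle\le e^{(f,(-\Delta)^{-1}f)/2\beta}. \tag{6}$$

c) If the matrices $U_{xy}\in SO(N)$ equal $1$ on all but finitely many bonds, then
$$\big\langle e^{\beta\sum\phi_x\cdot(U_{xy}-1)\phi_y}\big\rangle\le1. \tag{7}$$

*Proof.* For a) and b) see [12]. Part c) is the diamagnetic inequality, cf. [13]. On the torus, expand the weights of the bonds crossing a mirror in tensor powers. The Schwarz inequality gives $Z(U)^2\le Z(U^+)Z(U^-)$, where $U^\pm$ are the reflected halves of $U$, with $1$ on the crossing bonds. Hence a maximizer of $Z(U)$ with the fewest nontrivial bonds has none. ∎

A square torus is not cut in two by a diagonal, so the next statement needs an argument.

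**Lemma 2.** The state is RP for the lines $x_1\pm x_2=j$, $j\in\mathbb Z$.

*Proof.* For a continuous local function $O$ and a subgroup $\Gamma\subset\mathbb Z^2$ of finite index, let
$$\mathsf P(O)=\lim\,|\Gamma\cap\mathbb T|^{-1}\log\Big\langle\exp\sum_{z\in\Gamma\cap\mathbb T}\tau_zO\Big\rangle_{\mathbb T} \tag{8}$$
along growing tori $\mathbb T$. Boundary conditions contribute only surface terms. Hence $\mathsf P$ is the same for straight and for tilted tori, and Jensen's inequality gives $\nu(O)\le\mathsf P(O)$ for every $\Gamma$-invariant Gibbs state $\nu$.

*Step 1: in a periodic Gibbs state $\nu$, the rows $0$ and $1$ are exchangeable.* Let $s,s'$ be the spins of these rows above an interval $I$. Write
$$k(s,s')=e^{\beta s\cdot s'}=(\Phi(s),\Phi(s')),\qquad \Phi(s)=\bigoplus_j(\beta^j/j!)^{1/2}s^{\otimes j}.$$
Every antisymmetric polynomial $Q(s,s')$ equals $(\Phi(s),Y\Phi(s'))$ for some antisymmetric $Y$ of finite rank. Take $\Gamma=d\mathbb Z^2$, with $d>|I|$ a period of $\nu$.

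On the torus $Z=\mathrm{Tr}\,\mathcal T^n$, where $\mathcal T\ge0$ acts on the tensor product of these Fock spaces along a row. Inserting $\prod_z\tau_z(1+\epsilon Q/k)$ gives $\mathrm{Tr}(\mathcal T^d\mathcal U)^{n/d}$, where $\mathcal U$ is a tensor product of $n/d$ factors $1+\epsilon Y$. Each factor has norm at most $(1+\epsilon^2\|Y\|^2)^{1/2}$. Hölder's inequality for traces then yields $\nu(\log(1+\epsilon Q/k))\le\frac12\epsilon^2\|Y\|^2$ for small $\epsilon$ of either sign. So $\nu(Q/k)=0$, and these functions are dense among the antisymmetric ones.

*Step 2: the rows $0$ and $1$ determine a Gibbs state.* Let now $s,s'$ be the spins above $I$ in the rows $j\ge1$ and $j+1$. Let $u(s)$ be the weight of the bonds touching $s$ that do not occur in $k(s,s')$. Let $F$ be a local function of the rows $0,\dots,j$. Exchanging $s$ with an integration variable in the DLR equation gives
$$\nu\Big(\frac{F(s)}{k(s,s')}\int g(\tilde s)k(\tilde s,s')\,d\tilde s\Big)=\nu\Big(\frac{g(s)}{u(s)}\int F(\tilde s)u(\tilde s)\,d\tilde s\Big).$$
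The right side involves only the rows $0,\dots,j$. The kernel $e^{\beta s\cdot s'}$ has a nonzero eigenvalue on every spherical harmonic. So the functions on the left span a dense set of functions of these rows and of $s'$. We proceed by induction, upwards and downwards.

By Steps 1 and 2, a periodic Gibbs state is invariant under all reflections in lines between rows or columns. It is therefore invariant under $2\mathbb Z^2$.

*Step 3.* Suppose that $O=-F\,\theta F$ has $\langle O\rangle>0$ for a diagonal reflection $\theta$. The lines $x_1\pm x_2\in d\mathbb Z$ cut the plane into diamonds. Take $d$ odd and large, and translate $O$ into one diamond. Let $\bar O$ be the sum of $O$ and its three mirror images in a $2\times2$ array of diamonds. Let $\Gamma$ be generated by $(d,\pm d)$.

On tori with periods $(n,\pm n)$, $d\mid n$, multiply (5) by $\exp(\epsilon\sum_z\tau_z\bar O)$ and normalize. This measure is RP for the lines bounding the diamonds. By convexity, a limit state satisfies $\nu_\epsilon(\bar O)\ge\mathsf P(\epsilon\bar O)/\epsilon\ge4\langle O\rangle$.

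Letting $\epsilon\downarrow0$, we obtain a periodic Gibbs state $\nu$, RP for the same lines, with $\nu(\bar O)>0$. Since $\nu$ is $2\mathbb Z^2$-invariant and $d$ is odd, $\nu$ is RP for all diagonal lines. Hence $\nu(\bar O)\le0$, a contradiction. ∎

Let $\theta$ now be the reflection $x_1\mapsto-x_1$, and let $F$ be supported in $x_1\ge0$. By Lemma 1a, $\tau_{(1,0)}$ is a positive contraction and $\tau_{(0,1)}$ is unitary for the form $\langle\theta F\,F'\rangle$. So there is a finite positive measure $\mu_F$ on $[0,\infty]\times[-\pi,\pi]$ with
$$\langle\theta F\,\tau_xF\rangle=\int e^{-x_1\omega+ix_2p}\,d\mu_F(\omega,p),\qquad x_1\ge0. \tag{9}$$
In particular the **mass** $m=-\lim n^{-1}\log G(n,0)$ exists, and $|G(x)|\le G(|x|_\infty,0)\le e^{-m|x|_\infty}$.

**Proposition 3.** For $\mu_F$-almost all $(\omega,p)$,
$$\sinh(\omega/2)\ge|\sin(p/2)|. \tag{10}$$

*Proof.* Translating $F$ by $(j,0)$ multiplies $\mu_F$ by $e^{-2j\omega}$. So we may assume that $F$ is supported in $x_1\ge|x_2|$. With $\varrho=e^{-\omega+ip}$ and $|z|,|z'|<1$, put
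$$\Xi(z,z')=\sum_{a,b\ge0}z^az'^b\,\langle\theta F\,\tau_{(a+b,a-b)}F\rangle=\int\frac{d\mu_F}{(1-z\varrho)(1-z'\bar\varrho)}.$$
The line $x_1+x_2=0$ separates $F$ from $\theta F$. In its Hilbert space, $\tau_{(1,1)}$ is a positive contraction by Lemma 2, and $\tau_{(1,-1)}$ is unitary. Hence $\Xi$ is analytic for $z\notin[1,\infty)$, $|z'|<1$. The other diagonal gives the same statement with $z$ and $z'$ exchanged.

Substitute $z=\tanh^2(\zeta/2)$, and likewise for $z'$. Then $\Xi$ is analytic for $|\mathrm{Im}\,\zeta|<\pi$, $|\mathrm{Im}\,\zeta'|<\pi/2$, and on the transposed tube. Bochner's theorem [16] states that a function analytic on a tube with connected base extends to the tube over the convex hull of the base. Thus $\Xi$ is analytic on $\mathcal S\times\mathcal S$, where $\mathcal S=\{|\mathrm{Im}\,\zeta|<3\pi/4\}$.

Parametrize $\mathcal S$ conformally by the unit disc, with $0\mapsto0$ and reals going to reals. Let $c_j(\varrho)$ be the Taylor coefficients of $(1-z\varrho)^{-1}$ in this parameter. The diagonal Taylor coefficients of $\Xi$ are $\int|c_j|^2d\mu_F$. Therefore $\sum r^{2j}|c_j(\varrho)|^2<\infty$ for all $r<1$, almost everywhere, and so $1/\varrho\notin z(\mathcal S)$.

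Finally, $z=1/\varrho$ is attained when $e^\zeta$ is a positive multiple of $-\sinh(\omega/2)-i\sin(p/2)$. Such a $\zeta$ can be found in $\mathcal S$ whenever (10) fails. ∎

## 3 Regular/Irregular Block Decomposition and Bounds

Let $\mathfrak g=so(N)$, with norm $|T|^2=\frac12\mathrm{tr}\,T^*T$ and standard orthonormal basis $t_a$. Then $\sum_a[[T,t_a],t_a]=-2(N-2)T$. A *connection* is a smooth $\mathfrak g$-valued one-form $A$ on the plane. It defines bond matrices $U_{xy}$ by the parallel transport $\dot U=UA$.

To a lattice square $B=z+[0,L]^2$ we assign the bonds with midpoints in $z+[0,L)^2$. We set
$$\mathcal F_B(\phi,U)=-\log\int\exp\Big(\beta\sum_{xy\in B}\phi_x\cdot U_{xy}\phi_y\Big)\prod_{x\in\mathrm{int}B}d\phi_x, \tag{11}$$
which depends only on the spins on $\partial B$. We write $E_B$ for the expectation given the spins outside $\mathrm{int}B$.

Let $\mathcal F_B^{(n)}$ be the $n$-th derivative in $A$ at $A=0$, and put $J_B=\mathcal F_B^{(1)}$, $H_B=\mathcal F_B^{(2)}$. The **stiffness** $h_B$ is the restriction of $H_B/|B|$ to constant connections. It does not depend on the unit of length.

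For a $\mathfrak g$-valued function $f$, let $X_f$ be the derivative along $\phi_x\mapsto e^{tf(x)}\phi_x$. Gauge covariance reads $\mathcal F_B(g\phi,A)=\mathcal F_B(\phi,g^{-1}Ag+g^{-1}dg)$. It gives
$$X_f\mathcal F^{(n)}(A_1,\dots,A_n)=\mathcal F^{(n+1)}(A_1,\dots,A_n,df)+\sum_j\mathcal F^{(n)}(A_1,\dots,[A_j,f],\dots,A_n). \tag{12}$$

Suppose that $B$ is divided into smaller squares $b$. We call the spins on their boundaries the *skeleton*. Under $E_B$ it has density proportional to $\exp(-\sum_b\mathcal F_b)$. Put $J=\sum_bJ_b$, $H=\sum_bH_b$ and $\xi_f=J(df)$. If $Y$ is a function of the skeleton and $f$ vanishes on $\partial B$, then
$$E_BX_fY=E_B\,\xi_fY,\qquad H_B(A,A)=E_BH(A,A)-\mathrm{Var}_BJ(A). \tag{13}$$

For a symmetric $N\times N$ matrix $\rho$, define $\hat\rho\,T=\rho T+T\rho$ on $\mathfrak g$. For constant $A=(A_1,A_2)$ let
$$\Pi_\rho(A,A)=\sum_\mu\mathrm{tr}(\rho A_\mu^*A_\mu)=\sum_\mu(A_\mu,\hat\rho A_\mu). \tag{14}$$
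For $\rho=\kappa\,vv^*$ this is the stiffness of a sphere with coupling $\kappa$ and spin direction $v$. We write $h\preceq\kappa$ if $h\le\Pi_\rho$ for some $\rho$ with $\mathrm{tr}\,\rho\le\kappa$. This condition is convex.

The eigenvalues of $\hat\rho$ are the sums of two eigenvalues of $\rho$. Since $N\ge4$, it follows that $\hat\rho\ge0$ implies $\hat\rho\le\mathrm{tr}\,\rho$.

We use the scales
$$q=\lceil e^{\log^2\beta}\rceil,\quad r_0=q^2,\quad r_1=e^Dr_0,\quad R=qr_1,\quad L_k=qR^k. \tag{15}$$
Here $D=\beta^{1/4}+O(1)$ is chosen so that $e^D$ is a power of $2$. We take $k\le10\beta^{3/4}$, so all lengths are $e^{O(\beta)}$. A quantity is **negligible** if it is bounded by $\beta^{O(1)}q^{-c}$ with $c>0$.

The *$k$-blocks* are the squares of the grid $L_k\mathbb Z^2$. Inside a $(k+1)$-block $B$ we measure lengths in units of $L_k$, so that $B$ has side $R$. We group its $k$-blocks $b$ into *cells* $c$ of side $q$ and centre $x_c$, and we write $h_c$ for the average of $h_b$ over the cell.

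To each block $B$ we attach $e^{O(\beta)}$ probability measures on the bond matrices of $B$, called *tests*. They do not depend on the spins, and they are specified in the proofs of Lemmas 4 and 5. For a $0$-block, $\pi_B$ is the average of its tests. For the other blocks, $\pi_B$ is half the average of the tests plus half the average of the $\pi_b$, $b\subset B$. Put
$$W_B=\int e^{\mathcal F_B(\phi,1)-\mathcal F_B(\phi,U)}\,\pi_B(dU). \tag{16}$$
By (7) and conditional independence, distinct $k$-blocks satisfy
$$\Big\langle\prod_iW_{B_i}\Big\rangle\le1. \tag{17}$$

**Definition.** A $k$-block is *regular* if $W_B\le e^{\Lambda_k}$, where $\Lambda_k=\beta^5-k\beta^3$. In a $(k+1)$-block, let $\widetilde W$ be (16) with $\mathcal F_B$ replaced by $\sum_b\mathcal F_b$. The skeleton is *good* if $\widetilde W\le e^{\Lambda_k-\beta^2}$.

We have $E_B\widetilde W=W_B$. So in a regular block the skeleton is good with conditional probability at least $1-e^{-\beta^3/2}$. All expressions that we shall integrate are bounded by $e^{O(\beta)}$, and therefore the other skeletons contribute negligibly.

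On a good skeleton every $k$-block $b\subset B$ is regular. Moreover $\exp\sum_b(\mathcal F_b(\phi,1)-\mathcal F_b(\phi,U))$ has integral at most $e^{\beta^5}$ against each test of $B$.

**Lemma 4.** Let $b$ be regular, and let $\|\cdot\|_b$ be the $C^2$ norm on $b$ in units of its side. Then $\mathcal F_b(A)-\mathcal F_b(0)$ is analytic and bounded by $1$ on the complex ball $\|A\|_b\le\beta^{-6}$. In particular, for $n\le4$,
$$|\mathcal F^{(n)}_b(A_1,\dots,A_n)|\le O(\beta^{6n})\prod_j\|A_j\|_b. \tag{18}$$

*Proof.* For each rectangular array of parallel bonds in a block, with longer side $d$ in lattice units, we include as tests the point masses at $U=e^{\pm t_a/d}$ on the array and $U=1$ elsewhere. Such a test changes the exponent in (11) by $\pm Y/d+O(\beta)$, where $Y=\beta\sum\phi_x\cdot t_a\phi_y$ is summed over the array. Regularity gives $E_be^{\pm Y/d}\le e^{2\beta^5}$. Hence $E_b\exp(|Y|/\beta^5L)\le O(1)$, where $L$ is the side of $b$.

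A general $A$ changes the exponent by $\beta\sum\phi_x\cdot(\int_x^yA)\phi_y+O(\beta\|A\|_b^2)$. After summation by parts in both variables, the first term is a combination of the $Y/L$, with coefficients of total modulus $O(\|A\|_b)$. By Jensen's inequality the partition function changes by a factor $1+O(1/\beta)$ on the stated ball. Cauchy's estimates give (18). ∎

The current $J$ has to be controlled as a distribution. Let $r\in[r_0,r_1]$ be $r_0$ times a power of $2$. Consider the squares $Q$ of side $20r$, with corners in $r\mathbb Z^2$, whose concentric doubles $2Q$ lie in $B$. Let $\|J\|_Q$ be the supremum of $|J(A)|$ over all $A$ supported in $Q$ with $|\partial^\alpha A|\le r^{-1-|\alpha|}$ for $|\alpha|\le10$.

**Lemma 5.** Assume that all regular $k$-blocks satisfy $h_b\preceq\kappa_k$, where $\beta^{-2}\le\kappa_k\le2\beta$. Put $\kappa=\kappa_k+\beta^{-10}$. On a good skeleton the following hold.

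a) For each cell, $h_c\ge-\kappa$, and there is a $\rho$ with $\mathrm{tr}\,\rho=\kappa$, $\hat\rho\ge0$ and $h_c\le\Pi_\rho$.

b) For each $r$,
$$\sum_Q\|J\|_Q^2\le O(1)\,\kappa R^2/r^2. \tag{19}$$

*Proof.* a) We include the point masses at the constant connections $\pm q^{-1/2}A$, restricted to the bonds of one cell, with $A$ in a $q^{-1}$-net of the unit sphere. Adding the bounds for the two signs and using Lemma 4 gives $q\,h_c(A,A)+O(\beta^{24})\ge-2\beta^5$. So the negative part of $h_c$ is negligible. Now average the matrices $\rho$ belonging to the blocks of $c$, and add the multiple of the identity that makes the trace equal to $\kappa$.

b) Let $A_{Q,n}$ be the product of $r^{-1}$, a fixed bump equal to $1$ on $Q$ and supported in $2Q$, a real Fourier mode of $2Q$ with frequency $n\in\mathbb Z^2$, and a basis element of $\mathfrak g^2$. Fourier expansion gives
$$\|J\|_Q\le O(1)\sum_n(1+|n|)^{-10}|J(A_{Q,n})|.$$
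The tests of Lemma 4 for $B$, Jensen's inequality and summation by parts give $|J(A_{Q,n})|\le O(\beta^5)(1+|n|)^2$. So the terms with $|n|>q^{1/4}$ are negligible.

Fix one of the remaining modes. Split the squares $Q$ into $O(1)$ classes with disjoint doubles, and fix a class. Put $y_Q=\kappa^{-1/2}J(A_{Q,n})$, so that $|y_Q|\le q$. We include as a test the law of
$$A=\kappa^{-1/2}\sum_Qj_QA_{Q,n},$$
where the $j_Q\in[-q,q]$ are independent integers with weights proportional to $e^{-j_Q^2}$.

These connections are negligibly small, and each $A_{Q,n}$ is constant on cells up to negligible multiples of $1/r$. Part a) and Lemma 4 therefore give
$$\sum_b(\mathcal F_b(A)-\mathcal F_b(0))\le\sum_Q(j_Qy_Q+Cj_Q^2),\qquad C=O(1).$$
Keeping a single term of the test, we obtain for every choice of the $j_Q$
$$-\sum_Q\big(j_Qy_Q+(C+1)j_Q^2\big)\le\beta^5+R^2/r^2\le2R^2/r^2.$$
Take $j_Q$ nearest to $-y_Q/(2C+2)$. Then $\sum y_Q^2\le O(R^2/r^2)$, and Minkowski's inequality in $n$ yields (19). ∎

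The coefficient $N-2$ will come from the following piece of linear algebra.

**Lemma 6.** For symmetric $\rho,\rho'$ and $T\in\mathfrak g$, let $\mathcal C=\mathrm{tr}_{\mathfrak g}\big(\hat\rho\,(\mathrm{ad}\,T)\,\hat\rho'\,(\mathrm{ad}\,T)^*\big)$. Then
$$\mathcal C=(N-4)\,\mathrm{tr}(\rho T\rho'T^*)+\mathrm{tr}\Big[\big((\mathrm{tr}\rho')\rho+(\mathrm{tr}\rho)\rho'+\mathrm{tr}(\rho\rho')-4\rho\rho'\big)T^*T\Big]. \tag{20}$$
If $\mathrm{tr}\,\rho=\mathrm{tr}\,\rho'=\kappa$ and $\hat\rho,\hat\rho'\ge0$, there is a symmetric matrix $\Sigma(\rho,\rho')$, independent of $T$, with
$$\mathcal C\le\mathrm{tr}(\Sigma\,T^*T),\qquad\mathrm{tr}\,\Sigma=(N-2)\kappa^2. \tag{21}$$

*Proof.* Identify $\mathfrak g$ with the antisymmetric tensors in $\mathbb R^N\otimes\mathbb R^N$. Each of the four factors in $\mathcal C$ then has the form $Y\otimes1+1\otimes Y$. Insert the projection $\frac12(1-\text{flip})$ and multiply out.

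The identity contributes $N\,\mathrm{tr}(\rho T\rho'T^*)$ and the first three terms in the bracket. The flip contributes $-4\,\mathrm{tr}(\rho T\rho'T^*)-4\,\mathrm{tr}(\rho\rho'T^*T)$. This is (20).

Since $0\le\hat\rho,\hat\rho'\le\kappa$, we have
$$\mathrm{tr}(\rho T\rho'T^*)+\mathrm{tr}(\rho\rho'T^*T)=(\hat\rho T,\hat\rho'T)\le\tfrac\kappa2\,(T,(\hat\rho+\hat\rho')T).$$
As $N-4\ge0$, we obtain (21) with
$$\Sigma=\tfrac{N-2}2\kappa(\rho+\rho')+\mathrm{tr}(\rho\rho')-\tfrac N2(\rho\rho'+\rho'\rho).\qquad∎$$

## 4 The Flow, Proof of Mass Generation

### 4.1 One Renormalization Step

**Proposition 7.** Under the assumptions of Lemma 5, and for any $\eta\in(0,1]$, every regular $(k+1)$-block satisfies $h_B\preceq\kappa'$, where
$$\kappa'=\kappa-\frac{N-2}{2\pi}(2\eta-\eta^2)D+O\Big(\eta+\eta^2D^2(\kappa^{-1/2}+\kappa^{-1})\Big)+\text{negligible}. \tag{22}$$

*Proof.* Fix a constant connection with $|A|=1$. Write $E=E_B$, $\gamma=\eta/\kappa$, $\psi_0=D/4\pi$ and $A^a=[A,t_a]$. The letter $\mathsf r$ stands for any error of the form $O(\gamma^2D^2(\kappa+\kappa^{3/2}))$ plus a negligible one. All integrations by parts are performed on the whole space of skeletons, and all estimates on the good ones.

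*(i) The test function.* Choose a smooth function $\psi(r)$, with $\psi^{(j)}=O(r^{-j})$ for $j\ge1$, such that
$$\psi=\psi_0\ \text{ for }r\le r_0,\qquad\psi=\tfrac1{4\pi}\log(r_1/r)\ \text{ for }2r_0\le r\le r_1/2,\qquad\psi=0\ \text{ for }r\ge r_1.$$
Let $\chi$ be smooth on the scale $r_1$, equal to $0$ within distance $100r_1$ of $\partial B$ and to $1$ beyond distance $200r_1$. Define
$$\mathcal K(x,y)=\gamma\,\chi(x)\chi(y)\,\psi(|x-y|)\sum_{\mu,a}(x-y)_\mu\,A^a_\mu\otimes t_a=\sum_if_i(x)\otimes g_i(y). \tag{23}$$
The last sum is a rapidly convergent expansion in smooth functions vanishing on $\partial B$.

The kernel is symmetric under the exchange of its two slots, and it vanishes at $x=y$. With $r=\max(|x-y|,r_0)$ we have
$$\mathcal K=O(\gamma Dr),\qquad\nabla\mathcal K=O(\gamma D),\qquad\nabla^2\mathcal K=O(\gamma/r), \tag{24}$$
and each further derivative gains a factor $1/r$.

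Call a cell *inner* if its distance from $\partial B$ exceeds $300r_1$. The other cells make up a fraction $O(1/q)$ of $B$. For $x$ in an inner cell and $|x-y|\le r_0$,
$$\sum_idf_i(x)\otimes g_i(y)=\gamma\psi_0\sum_aA^a\otimes t_a,\qquad\sum_idf_i(x)\otimes dg_i(y)=0. \tag{25}$$

Put $\mathcal D=\sum_iX_{g_i}X_{f_i}$ and $F=\sum_i(\xi_{f_i}\xi_{g_i}-X_{f_i}\xi_{g_i})$. By (13), $E\,FY=E\,\mathcal DY$ for smooth $Y$. In particular $EF=0$, and $\mathrm{Var}(J(A)-F)\ge0$ gives
$$R^2h_B(A,A)\le E\,H(A,A)-2E\,\mathcal DJ(A)+E\,\mathcal DF. \tag{26}$$

*(ii) The local terms.* By (12) and (25), a block $b$ in an inner cell satisfies exactly
$$\mathcal DJ_b(A)=\gamma\psi_0\,\mathcal R(h_b),\qquad\mathcal R(h):=2\sum_ah(A^a,A^a)-2(N-2)h(A,A).$$
Leibniz' rule, the symmetry of $\mathcal K$ and one integration by parts give
$$E\,\mathcal DF=2E\sum_{i,j}(X_{f_j}\xi_{f_i})(X_{g_j}\xi_{g_i})+E\sum_i\big(2X_{g_i}\mathcal D\xi_{f_i}-\mathcal DX_{f_i}\xi_{g_i}\big).$$
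In the last sum, four vector fields coming from two copies of $\mathcal K$ act on a single $\mathcal F_b$. By (12) this produces terms $\mathcal F_b^{(n)}$ with $1\le n\le4$. Each argument is a pointwise commutator containing exactly one differentiated function.

For $n=1$, one copy of $\mathcal K$ is undifferentiated and evaluated on the diagonal, so the term vanishes. In inner cells, every term with two derivatives on the same copy vanishes by (25). There remain the terms with $n=2$ and one derivative on each copy. Their arguments are constant, so they average to $O(\gamma^2D^2\kappa)$ over the cell, by Lemma 5a.

In the other cells all local terms are $\beta^{O(1)}$ per block by (18), so their total contribution is negligible. Writing $\mathrm{av}_c$ for the average over inner cells, we have obtained
$$h_B(A,A)\le E\,\mathrm{av}_c\big[h_c(A,A)-2\gamma\psi_0\mathcal R(h_c)\big]+\frac2{R^2}E\sum_{i,j}(X_{f_j}\xi_{f_i})(X_{g_j}\xi_{g_i})+\mathsf r. \tag{27}$$

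*(iii) Completion.* The form $\mathcal R(h)$ is not monotone in $h$, so we cannot simply replace $h_c$ by its upper bound. Instead we add a positive term.

If $h_c$ has the properties in Lemma 5a, let $\rho_c$ be the matrix of least Hilbert–Schmidt norm allowed there, and put $\mathsf s_c=\Pi_{\rho_c}-h_c$. Otherwise put $\mathsf s_c=0$. Then $0\le\mathsf s_c\le2\kappa$, and $\mathsf s_c$ is covariant under a common rotation of the spins of $c$. Thus, if $g$ is constant on $c$,
$$X_g\mathsf s_c(A',A'')=\mathsf s_c([A',g],A'')+\mathsf s_c(A',[A'',g]).$$

For an inner cell consider the random constant connection $w=2\sum_idf_i(x_c)\,\xi_{g_i}$. By (25), the vector fields occurring in $w$ are constant on $c$. Integration by parts therefore gives
$$E\,\mathsf s_c(A,w)=\gamma\psi_0\,E\big[\mathcal R(\mathsf s_c)-2(N-2)\mathsf s_c(A,A)\big],$$
$$E\,\mathsf s_c(w,w)=4E\sum_{i,j}\mathsf s_c(df_i(x_c),df_j(x_c))\,X_{g_j}\xi_{g_i}+O(\gamma^2D^2\kappa).$$
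Evaluate the positive form $\mathsf s_c$ on $(1-2(N-2)\gamma\psi_0)A-w$. This yields
$$0\le E\Big[\mathsf s_c(A,A)-2\gamma\psi_0\mathcal R(\mathsf s_c)+4\sum_{i,j}\mathsf s_c(df_i(x_c),df_j(x_c))\,X_{g_j}\xi_{g_i}\Big]+\mathsf r. \tag{28}$$
We add the average of (28) to (27). In the linear terms $h_c$ then becomes $\Pi_{\rho_c}$. Formula (20) with $\rho'=\frac12$ shows that
$$\mathcal R(\Pi_{\rho_c})=\Pi_{2\kappa-4\rho_c}(A,A),\qquad\mathrm{tr}(2\kappa-4\rho_c)=2(N-2)\kappa.$$

*(iv) The nonlocal terms.* In the double sums insert $X_f\xi_{f'}=H(df',df)+J([df',f])$. Each resulting term pairs two points $x,y$ through two copies of $\mathcal K$. We replace $H$ on each cell by $q^2h_c$, evaluated at the centre. By (18) and (24) the error is negligible, because $q/r_0=1/q$.

Decompose the terms containing $J$ by a smooth dyadic partition in $|x-y|$, with first piece $|x-y|\le2r_0$. Localize the piece of scale $r$ to the squares $Q$.

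A term with one $J$ contains the kernel $\nabla^2\mathcal K\,\nabla\mathcal K=O(\gamma^2D/r)$ and a factor $h_c$ or $\mathsf s_c$. By (19) its piece of scale $r$ is at most
$$O(\gamma^2D\kappa)\sum_Qr^2\|J\|_Q\le O(\gamma^2D\kappa^{3/2}R^2).$$
A term with two $J$'s contains $\mathcal K\,\nabla^2\mathcal K=O(\gamma^2D)$, and its piece of scale $r$ is at most
$$O(\gamma^2D)\sum_Qr^2\|J\|_Q^2\le O(\gamma^2D\kappa R^2).$$
There are $O(D)$ scales, so all these terms go into $\mathsf r$.

For the terms without $J$, let $M=\nabla_x\nabla_y\mathcal K(x_c,x_{c'})$, viewed as a matrix on $\mathfrak g^2$, and put $\{h,h'\}=\mathrm{tr}(hMh'M^*)$. Pairs of cells that are not both inner contribute negligibly, by (24). By symmetry in $c,c'$, the remaining pairs give
$$\frac{q^4}{R^2}\sum_{c,c'}\big(2\{h_c,h_{c'}\}+4\{\mathsf s_c,h_{c'}\}\big)=\frac{2q^4}{R^2}\sum_{c,c'}\big(\{\Pi_{\rho_c},\Pi_{\rho_{c'}}\}-\{\mathsf s_c,\mathsf s_{c'}\}\big).$$
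We drop the last term, since $\{\mathsf s_c,\mathsf s_{c'}\}\ge0$.

At the point $(r,0)$, the nonzero second derivatives of $z_\alpha\log|z|$ are $\partial_1^2$ and $\partial_2^2$ for $\alpha=1$, and $\partial_1\partial_2$ for $\alpha=2$. All of them equal $1/r$. Hence, in the range where $\psi$ is logarithmic,
$$\sum_{\mu,\nu}\partial_\mu\partial_\nu(z_\alpha\psi)\,\partial_\mu\partial_\nu(z_{\alpha'}\psi)=\frac{\delta_{\alpha\alpha'}}{8\pi^2|z|^2}.$$
In that range Lemma 6 therefore gives
$$\{\Pi_{\rho_c},\Pi_{\rho_{c'}}\}\le\frac{\gamma^2}{8\pi^2|x_c-x_{c'}|^2}\,\Pi_{\Sigma(\rho_c,\rho_{c'})}(A,A).$$
The integral of $1/(8\pi^2|z|^2)$ over this range is $\psi_0+O(1)$. The two end ranges contribute $O(\gamma^2\kappa^2)$.

*(v) Conclusion.* Every main term is now of the form $\Pi_\rho(A,A)$, with a matrix that does not depend on $A$. The errors are bounded by multiples of $\Pi_1(A,A)=2|A|^2$. The trace of the sum of the main terms is
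$$\kappa-2\gamma\psi_0\cdot2(N-2)\kappa+2\gamma^2\psi_0(N-2)\kappa^2,$$
up to the errors already listed. This is (22). ∎

### 4.2 Iteration of the Step

**Proposition 8.** There are $k_*\le10\beta^{3/4}$ and positive numbers $\kappa_0,\dots,\kappa_{k_*}$ such that every regular $k$-block satisfies $h_B\preceq\kappa_k$, and
$$\kappa_k=\beta-\frac{N-2}{2\pi}\log L_k+O(\beta^{3/4}\log^2\beta),\qquad\kappa_{k_*}\le\beta^{-2}. \tag{29}$$

*Proof.* For a $0$-block, differentiate (11) twice and drop the variance. Use $2A\phi_x\cdot A\phi_y\le|A\phi_x|^2+|A\phi_y|^2$. This gives $h_B\le\Pi_\rho+O(\beta/q)$, where $\rho$ is $\beta$ times the average of $E_B\phi_x\phi_x^*$ over the block. So we may take $\kappa_0=\beta+1$.

As long as $\kappa_k\ge C_1D^2$, with $C_1$ large, we take $\eta=1$ and
$$\kappa_{k+1}=\kappa_k-\frac{N-2}{2\pi}D+C(1+D^2\kappa_k^{-1/2}).$$
Each such step decreases $\kappa_k$ by at least a constant times $D$. So $\sum\kappa_k^{-1/2}=O(\beta^{1/2}/D)$, and the accumulated error is $O(\beta^{3/4})$.

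Afterwards we take $\eta=c_1\min(\kappa^{1/2},\kappa)/D$, with $c_1$ small. Then (22) permits $\kappa_{k+1}=\kappa_k-c_2\min(\kappa_k^{1/2},\kappa_k)$, with a small $c_2>0$. After $O(D)$ such steps we are below $\beta^{-2}$. Since $\log L_k=kD+O((k+1)\log^2\beta)$, (29) follows. ∎

We shall use the stiffness bound in the following form.

**Lemma 9.** Let $k\le k_*$, and let $\Omega$ be a square of side $e^{O(\beta)}$ made of $k$-blocks. Let $W_\Omega$ be the average of $E_\Omega W_b$ over these blocks. Let $\chi$ be a smooth real function vanishing on $\partial\Omega$. Assume that, in block units, $\sum_b\|d\chi\|_b^2\le\beta^{O(1)}$ and $\sum_b\|d\chi\|_b\|\nabla d\chi\|_b$ is negligible. Then for $|T|=1$,
$$E_\Omega\,\xi_{\chi T}^2\le\kappa_k\int|\nabla\chi|^2+\text{negligible}+e^{-\beta^4}W_\Omega. \tag{30}$$

*Proof.* By (12) and (13), the left side equals $E_\Omega H(T\,d\chi,T\,d\chi)$. The probability that some block is irregular is at most $e^{-\beta^5/3}W_\Omega$. On regular blocks we replace $d\chi$ by a constant, using (18), and apply Proposition 8.

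This gives $0\le E_\Omega\,\xi_{\chi T}^2\le(T,\hat\rho T)$ for all $T\in\mathfrak g$, with a single $\rho$ whose trace is bounded by the right side of (30). Hence $\hat\rho\ge0$, and so $\hat\rho\le\mathrm{tr}\,\rho$. ∎

### 4.3 Exponential Decay of the Two-Point Function

**Proposition 10.** With $n=\lceil\beta\rceil$ and $\ell=nqL_{k_*}$, we have $0\le G(x)\le O(1)\,e^{-|x|/\ell}$.

*Proof.* For $0\le j\le n$, let $\Omega_j$ be the centred square of side $2(n+j)qL_{k_*}$. Let $T$ generate the rotations of the first two spin components, and put $\varepsilon_x=\mathrm{sign}\,\phi_x^1$. For $x\in\Omega_0$ set
$$u_j=E_{\Omega_j}\varepsilon_x,\qquad\Phi_j=\sup_\alpha|u_j\circ e^{\alpha T}|.$$

Choose $\chi$ equal to $1$ on $\Omega_{j-1}$ and to $0$ on $\partial\Omega_j$, smooth on the scale $qL_{k_*}$. Then $\int|\nabla\chi|^2=O(\beta)$, and Lemma 9 gives $E_{\Omega_j}\xi_{\chi T}^2\le O(1/\beta)+e^{-\beta^4}W_{\Omega_j}$. By (13),
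$$\frac d{d\alpha}\,u_j\circ e^{\alpha T}=E_{\Omega_j}\big[\xi_{\chi T}\;u_{j-1}\circ e^{\alpha T}\big].$$
A rotation by $\pi$ changes the sign of $u_j$. Integrating over an interval of length $\pi$, and using the Schwarz inequality and $\Phi_{j-1}\le1$, we get
$$\Phi_j^2\le O(1/\beta)\,E_{\Omega_j}\Phi_{j-1}^2+O(e^{-\beta^4})\,W_{\Omega_j}.$$
Since $E_{\Omega_n}W_{\Omega_j}\le4W_{\Omega_n}$, iteration yields
$$|E_{\Omega_n}\varepsilon_x|\le e^{-\frac13\beta\log\beta}(1+W_{\Omega_n}). \tag{31}$$

Given the spins, open the bonds independently with probabilities $1-\exp(-2\beta(\phi_x^1\phi_y^1)_+)$. On the torus, condition on the bonds, on $|\phi^1|$ and on the other components. The signs $\varepsilon$ are then constant on each open cluster, and independent and symmetric from cluster to cluster [17]. Consequently $G(x)\ge0$, and $G(x)$ is at most $N$ times the probability of an open path from $0$ to distance $|x|_\infty$. Moreover
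$$\mathrm{Prob}(x_i\leftrightarrow z_i\text{ for all }i)\le\Big\langle\prod_i\varepsilon_{x_i}\varepsilon_{z_i}\Big\rangle.$$
We use these inequalities only for connections within fixed finite sets, so they pass to the limit state.

Call a translate of $\Omega_n$ by an element of $2\ell\mathbb Z^2$ *crossed* if an open path joins the corresponding translate of $\Omega_0$ to its boundary. Take $j$ disjoint translates. Sum over the $e^{O(\beta)}$ possible pairs of endpoints in each, and condition on the spins outside their interiors. By (31) and (17), all of them are crossed with probability at most
$$\big(2e^{O(\beta)}e^{-\frac13\beta\log\beta}\big)^j\le e^{-\beta j}.$$

If $|x|\ge20\ell$, an open path from $0$ to distance $|x|_\infty$ produces a self-avoiding chain of at least $|x|/8\ell$ neighbouring crossed translates. At least one ninth of them are mutually disjoint. There are at most $4^j$ chains of length $j$, and the claim follows. ∎

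### 4.4 The Block Spins at Weak Coupling

Put $\ell_t=e^{2\pi\beta t}$, $t_*=1/(N-2)$ and $\bar\kappa(t)=1-t/t_*$. Let $S_t$ be the average of $\phi_x$ over $|x|_\infty<\ell_t$.

By (6), each component of $S_s-S_t$ is sub-Gaussian with variance at most $|t-s|+O(1/\beta)$. Hence every sequence $\beta\to\infty$ has a subsequence along which the finite-dimensional distributions converge to those of a continuous process. We again call it $S_t$, and $|S_0|=1$. By (6), the limit is unchanged if the box defining $S_t$ is replaced by one of its quadrants.

We write $E_t$ for the conditional expectation of the limit process given $(S_u)_{u\ge t}$. In this subsection, constants may also depend on the times and weights under consideration.

**Lemma 11.** We have $E_tS_s=S_t$ for $s\le t$. For $|v|=1$ the following hold.

a) $E_t(v\cdot(S_s-S_u))^2\le u-s$ for $s<u\le t$.

b) The function $u\mapsto E_t(v\cdot S_u)^2$ is convex on $[0,t]$.

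c) For $0<s<t<t_*$,
$$E_t(v\cdot(S_s-S_t))^2\ge(t-s)\,\big(|S_t|^2-(v\cdot S_t)^2\big)/\bar\kappa(s).$$

d) If $\log|x|/2\pi\beta\to u\in(0,\infty)$, then $G(x)\to E|S_u|^2$.

*Proof.* By continuity it suffices to test against weights $V=V(S_{t_1},\dots,S_{t_j})$ that are positive and Lipschitz, with all $t_i\ge t'>t$. At finite $\beta$, a translation by $x$ changes $V$ by $O(|x|/\ell_{t'})$. Hence $\langle V\phi_x\rangle=\langle V\phi_0\rangle+o(1)$ for $|x|_\infty\le\ell_t$, which is the martingale property.

a) We may assume $u<t$. The average of $(v\cdot\tau_x(S_s-S_u))^2$ over $|x|_\infty<\ell_t$ is $|Y|^2$, for a vector $Y$ of linear observables. By (6), the Laplace transform of $Y$ is bounded by that of a Gaussian vector whose covariance $\mathsf C$ satisfies
$$\mathrm{tr}\,\mathsf C=u-s+o(1),\qquad\|\mathsf C\|=O(\ell_u^2/\ell_t^2).$$
Gaussian linearization gives $\langle e^{\beta|Y|^2/2}\rangle\le\det(1-\beta\mathsf C)^{-1/2}$. So $|Y|^2\le u-s+o(1)$ with probability tending to one. Since $V$ is almost translation invariant, a) follows.

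b) and d) Replace $V$ by the product of four factors $V^{1/4}$, each evaluated on the averages over one quadrant. This does not change the limit, and the new weight has all the symmetries of the square. Put $g(x)=\langle V\,(v\cdot\phi_0)(v\cdot\phi_x)\rangle$. Let $F$ be $v\cdot\phi_0$ times the two factors supported in $x_1>0$. By (9), for $x_1\ge0$,
$$g(x)=\int e^{-x_1\omega+ix_2p}\,d\mu_F+O\big(\min(1,|x|/\ell_{t'})\big). \tag{32}$$

Along a further subsequence, $\mu_F(\omega\le1/\ell_u)$ converges to a monotone function $\bar g(u)$. By (10) we have $|p|\le O(\omega)$. So (32) and the symmetry of $g$ show that $g(x)\to\bar g(u)$ whenever $\log|x|/2\pi\beta\to u$ and $u\in(0,t)$ is a continuity point of $\bar g$.

Averaging over pairs of points gives $\bar g(u)=E[V(v\cdot S_u)^2]$ at these points. The right side is continuous, so this identity holds on all of $(0,t)$. The choice $V=1$ proves d).

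Let $p_n(y)$ be the probability that simple random walk started at $(n,0)$ first meets the vertical axis at $(0,y)$. Its Fourier transform is $e^{-n\omega_0(p)}$, where $\sinh(\omega_0/2)=|\sin(p/2)|$. Also $p_n(y)$ is comparable to $n/(n^2+y^2)$ [19]. Proposition 3 says that $\omega\ge\omega_0(p)$. Hence (32) and the symmetry of $g$ give, for $1\le n\le\ell_t$ and some $c>0$,
$$g(n,0)\le\sum_yp_n(y)\,g(|y|,0)+e^{-c\beta}. \tag{33}$$

Consider the Markov chain that jumps from $n$ to $|y|$ with probability $p_n(y)$. The potential kernel $\mathfrak a$ of simple random walk is harmonic off the origin, and $\mathfrak a(n,0)=\frac2\pi\log n+O(1)$ [19]. So it is a martingale for this chain. Its increments have uniformly exponential tails, and their variance is bounded below.

Let $0<u_1<u<u_2<t$. Start the chain at $\lceil\ell_u\rceil$ and stop it when it leaves $(\ell_{u_1},\ell_{u_2})$. The mean duration is $O(\beta^2)$, and the overshoot of $\mathfrak a$ is $o(\beta)$ in mean. The probability of leaving upwards therefore tends to $(u-u_1)/(u_2-u_1)$. Optional stopping in (33) shows that $\bar g$ is convex.

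c) Let $k$ be maximal with $qL_k\le\ell_s$. By (29), $\kappa_k=\beta(\bar\kappa(s)+o(1))$. Let $\chi$ equal $1$ for $|x|\le2\ell_s$ and $0$ for $|x|\ge\ell_t$, with a smoothed logarithmic interpolation in between. Then $\int|\nabla\chi|^2=(1+o(1))/\beta(t-s)$.

Let $\Omega$ be a centred square of $k$-blocks, of side $O(\ell_t)$, containing the support of $\chi$. Removing $\Omega$ from the averages in $V$ changes $V$ by $o(1)$. Since $\chi=1$ on all blocks that meet the support of $S_s$, (13) gives, for any constant $z$,
$$\langle V\,v\cdot TS_s\rangle=\langle V\,\xi_{\chi T}\,(v\cdot S_s-z)\rangle.$$
Use $2y\,\xi Y\le Y^2+y^2\xi^2$, Lemma 9 and $\langle W_\Omega\rangle\le1$. In the limit we obtain, for all real $y,z$ and all $|T|=1$,
$$2y\;v\cdot TS_t\le E_t(v\cdot S_s-z)^2+y^2\,\bar\kappa(s)/(t-s).$$
This holds almost surely for all parameters simultaneously, so we may optimize. Take $z=v\cdot S_t$, and let $T$ rotate the plane spanned by $v$ and $S_t$. Optimizing over $y$ gives c). ∎

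These inequalities determine the length of the block spin. Put $M(t)^2=\bar\kappa(t)^{(N-1)/(N-2)}$.

**Proposition 12.** For $0\le t<t_*$ we have $|S_t|=M(t)$ almost surely.

*Proof.* By Lemma 11b the monotone limit
$$a_t=\lim_{s\uparrow t}\,(t-s)^{-1}E_t(S_s-S_t)(S_s-S_t)^*$$
exists for every $t>0$. For $u\le t$, the matrix $-E_ta_u$ is the left derivative at $u$ of the convex function $u\mapsto E_tS_uS_u^*$. Lemma 11 thus says, for $0<s<t<t_*$,
$$E_t(S_s-S_t)(S_s-S_t)^*=\int_s^tE_ta_u\,du,\qquad a_t\le E_ta_s, \tag{34}$$
$$\big(|S_t|^2-S_tS_t^*\big)/\bar\kappa(t)\le a_t\le1. \tag{35}$$
In particular $a$ is the density of the quadratic variation of the continuous backward martingale $S$.

Put $\alpha_t=\mathrm{tr}\,a_t$. By (34) and (35), the function $y(u)=E_t|S_u|^2$ satisfies $y'\le-(N-1)y/\bar\kappa$ and $y(0)=1$. Hence $Z_t:=M(t)^2-|S_t|^2\ge0$.

Let $\bar\alpha=-(M^2)'=(N-1)M^2/\bar\kappa$. It satisfies $\bar\alpha'=-\bar\alpha/\bar\kappa$ and $\bar\alpha(0)=N-1$. Put $d_t=\alpha_t-\bar\alpha(t)$.

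Suppose that $Z=0$ on $[0,t_0]$, which is true for $t_0=0$. We show that $Z=0$ on $[0,t_0+\epsilon]$, where $\epsilon>0$ is uniform for $t_0$ in compact subsets of $[0,t_*)$. The constants $C$ below are uniform in the same sense. Let $\delta\le N$ be the supremum of $\|d_t^+\|_\infty$ over $t_0<t\le t_0+\epsilon$, and let $t$ lie in this interval.

Since $\alpha\le N$, the length $|S_t|$ is bounded below when $\epsilon$ is small. Put $n_t=S_t/|S_t|$ and $\alpha_t^\parallel=n_t\cdot a_tn_t$. By (34),
$$Z_t=E_t\int_{t_0}^td_u\,du\le(t-t_0)\delta.$$
By (35), $d_u\ge-CZ_u\ge-C\delta$. The martingale part of the increment of $|S|^2$ from $t$ to $t_0$ is $Z_t-\int_{t_0}^td_u\,du$, so it is bounded by $C(t-t_0)\delta$. Its quadratic variation is $4\int|S_u|^2\alpha_u^\parallel\,du$. Therefore
$$E_t\int_{t_0}^t\alpha_u^\parallel\,du\le C(t-t_0)^2\delta^2. \tag{36}$$

Next let $t_0<s<u\le t$, and let $P=1-n_un_u^*$. By (34), $E_u\mathrm{tr}(Pa_s)\ge\alpha_u-\alpha_u^\parallel$. By (35) and then (34),
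$$E_u\,n_u\cdot a_sn_u\ge\frac{E_u|P(S_s-S_u)|^2}{\bar\kappa(s)}\ge\frac{u-s}{\bar\kappa(s)}\,(\alpha_u-\alpha_u^\parallel).$$
Adding these two bounds gives
$$\Big(1+\frac{u-s}{\bar\kappa(s)}\Big)(\alpha_u-\alpha_u^\parallel)\le E_u\alpha_s.$$
The differential equation for $\bar\alpha$ turns this into
$$d_u^+\le E_ud_s^++\alpha_u^\parallel+C(u-s)^2. \tag{37}$$

Assume $\delta>0$, and put $\eta=(t-t_0)\delta/N$. For $0<z<\eta$ consider the points $u_j=t-z-j\eta$, $j\ge0$, that exceed $t_0$. By (34), $d_t^+\le E_td_{u_0}^++C\eta$. Between consecutive points we use (37).

At the last point $u\le t_0+\eta$ we have $d_u^+\le\alpha_u^\parallel+C\eta$. For $t_0>0$ this follows from (34) and $\alpha_{t_0}=\bar\alpha(t_0)$. For $t_0=0$ it follows from $\alpha_u-\alpha_u^\parallel\le N-1$, a consequence of (35). Altogether
$$d_t^+\le C\eta+E_t\sum_j\alpha_{u_j}^\parallel.$$
Averaging over $z$ and using (36), we find
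$$d_t^+\le C\eta+C(t-t_0)^2\delta^2/\eta\le C\epsilon\delta.$$
Thus $\delta\le C\epsilon\delta$, which is impossible for small $\epsilon$. Hence $\delta=0$, and $Z$ vanishes up to $t_0+\epsilon$. ∎

### 4.5 The Mass and the Two-Point Function

**Theorem.** Let $N\ge4$, and for each $\beta$ let $\langle\cdot\rangle$ be any infinite volume limit of the periodic measures (5).

a) For all sufficiently large $\beta$ and all $x$,
$$0\le G(x)\le O(1)\,e^{-m'|x|},\qquad m'=\exp\Big\{-\frac{2\pi\beta}{N-2}-O(\beta^{3/4}\log^2\beta)\Big\}.$$

b) As $\beta\to\infty$,
$$\sup_{x\in\mathbb Z^2}\Big|G(x)-\Big(1-\frac{N-2}{2\pi\beta}\log(1+|x|)\Big)_+^{\frac{N-1}{N-2}}\Big|\longrightarrow0.$$

c) The mass satisfies
$$\lim_{\beta\to\infty}\frac1\beta\log m=-\frac{2\pi}{N-2}.$$

*Remarks.* The mass is that of the spin two-point function. We make no statement about $O(N)$-invariant observables. The error in a) is not claimed to be optimal, since (2) predicts $O(\log\beta)$.

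*Proof.* Part a) is Proposition 10, because (29) gives $\log\ell=\frac{2\pi\beta}{N-2}+O(\beta^{3/4}\log^2\beta)$.

For b), take any sequences $\beta\to\infty$ and $x=x(\beta)$. Pass to a subsequence along which the block spins converge and $\log(1+|x|)/2\pi\beta\to u\in[0,\infty]$.

- If $u=0$, then (6) gives $\langle|\phi_0-\phi_x|^2\rangle\to0$, so $G(x)\to1$.
- If $0<u<t_*$, then $G(x)\to M(u)^2$ by Lemma 11d and Proposition 12.
- If $u\ge t_*$, then (9) gives $0\le G(x)\le G(\lceil\ell_t\rceil,0)$ eventually, for every $t\in(0,t_*)$. The right side tends to $M(t)^2$, which is arbitrarily small for $t$ near $t_*$.

This proves b).

Finally, a) gives $m\ge m'$. For $0<t<t_*$, part b) gives
$$e^{-m\lceil\ell_t\rceil}\ge G(\lceil\ell_t\rceil,0)\ge M(t)^2/2$$
when $\beta$ is large. So $m\le C(t)\,e^{-2\pi\beta t}$, and letting $t\uparrow t_*$ proves c). ∎

## References

[1] Ch. Kopper: Mass generation in the large $N$-nonlinear σ-model, Commun. Math. Phys. **202** (1999) 89.

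[2] A. M. Polyakov, Phys. Lett. **B59** (1975) 79. E. Brézin, J. Zinn-Justin, Phys. Rev. **B14** (1976) 3110.

[3] P. Hasenfratz, F. Niedermayer, Phys. Lett. **B245** (1990) 529.

[4] A. Kupiainen: On the $1/n$ expansion, Commun. Math. Phys. **73** (1980) 273.

[5] M. G. Delgadino, S. A. Smith: Mass generation for the two dimensional $O(N)$ linear sigma model in the large $N$ limit, arXiv:2601.19630.

[6] OpenAI: Exponential decay in two-dimensional classical $O(n)$ models, preprint (2026), github.com/openai/math.

[7] J. Ding, F. Huang, P. Yang: Exponential decay for the two-dimensional Heisenberg model, arXiv:2611.04908.

[8] R. Li: A short proof of exponential decay in two-dimensional $O(N)$ models, arXiv:2612.44513.

[9] OpenAI: Sharp mass bounds for the two-dimensional $O(4)$ model, and: Exact mass asymptotics for the two-dimensional $O(4)$ lattice model, preprints (2026), github.com/openai/math.

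[10] OpenAI: The canonical massive continuum limit of the two-dimensional $O(3)$ model, preprint (2026), github.com/openai/math.

[11] Y. R. Pei: The massive phase of the two-dimensional Heisenberg model is stable under small anisotropy, arXiv:2611.01532.

[12] J. Fröhlich, B. Simon, T. Spencer, Commun. Math. Phys. **50** (1976) 79. J. Fröhlich, R. Israel, E. H. Lieb, B. Simon, Commun. Math. Phys. **62** (1978) 1.

[13] D. Brydges, J. Fröhlich, E. Seiler, Ann. Phys. **121** (1979) 227.

[14] Universal rotational invariance of three-dimensional spin models, arXiv:2612.26587.

[15] Z. Qiu: Universal rotational invariance of two-point functions in cubic lattice models: Ising, Potts and $O(N)$, arXiv:2611.35889.

[16] L. Hörmander: An Introduction to Complex Analysis in Several Variables, North-Holland, Theorem 2.5.10.

[17] R. G. Edwards, A. D. Sokal, Phys. Rev. **D38** (1988) 2009. U. Wolff, Phys. Rev. Lett. **62** (1989) 361. L. Chayes, Commun. Math. Phys. **197** (1998) 623.

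[18] N. D. Mermin: Absence of ordering in certain classical systems, J. Math. Phys. **8** (1967) 1061.

[19] G. F. Lawler, V. Limic: Random Walk: A Modern Introduction, Cambridge University Press (2010).
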